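\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\allowdisplaybreaks[3]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
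\newcommand{\sm}{\mathsf{m}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Finiteness with logarithmic forms]{On finiteness in quantum $K$-theory with logarithmic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the finiteness of the quantum $K$-ring of a flag variety from the structure sheaf of the space of stable maps to all of its sheaves of logarithmic forms. The resulting structure constants are rational functions, and we find their least common denominator for every $G/P$.
\end{abstract}

\maketitle

This note shows that the finiteness theorem for the quantum $K$-ring of a flag variety $X=G/P$ is the constant term of a stronger statement. The ring $QK_T(X)$ is built from the structure sheaves $\OO=\Omega^0$ of spaces of stable maps. If $\OO$ is replaced by $\sum_p(-y)^p\,\Omega^p(\log D)$, where $D$ is the boundary divisor, the same construction gives a ring $QK_{T,y}(X)$ whose fiber at $y=0$ is $QK_T(X)$. Let $\Delta_X$ be the denominator, in lowest terms, of
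\[
 Z_X=\prod_\beta\frac{1-y^{|\beta|}Q^\beta}{1-y^{|\beta|+1}Q^\beta}.
\]
Here $\beta$ runs over the positive coroots outside the Levi subgroup of $P$, $|\beta|$ is the height of $\beta$, and $Q^\beta$ is the Novikov monomial of its class in $H_2(X,\Z)$.

\begin{thm*}
For every $X=G/P$, the Schubert structure constants of $QK_{T,y}(X)$ are rational functions of the Novikov variables, with least common denominator exactly $\Delta_X$. After multiplication by $\Delta_X$ they are polynomials in $y$ and $Q$ over the representation ring of $T$, and their exponents in $Q$ lie in the Newton polytope $\Pi_X$ of $\Delta_X$.
\end{thm*}

\noindent
Theorem~\ref{t.main} is the precise statement, and it allows any number of marked points. The definition of the product only provides power series in $Q$. Since $\Delta_X\equiv1$ modulo $y^2$, the theorem implies that for every $p$ the coefficient of $y^p$ is a polynomial in $Q$, with exponents in $(1+\lfloor p/2\rfloor)\Pi_X$. The case $p=0$ is the usual finiteness theorem, which the proof does not assume. For complete flags in $\C^{r+1}$, and for $Gr(k,m)$ with $2k\le m$, the denominators are
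\[
 \prod_{1\le i\le j\le r}\bigl(1-y^{j-i+2}Q_i\cdots Q_j\bigr)
 \qquad\text{and}\qquad
 \prod_{i=1}^k\bigl(1-y^{m+1-i}Q\bigr).
\]

At $y=0$, finiteness was first obtained for Grassmannians, cominuscule varieties and further spaces of Picard rank one \cite{bm,bcmp1,bcmp2}. Anderson, Chen and Tseng treated $Fl_{r+1}$ \cite{act1}. The general case is due to Kato \cite{kato1,kato2} and to Anderson--Chen--Tseng, with an appendix by Iritani \cite{act2}. The recent positivity theorem \cite{pos} also concerns $y=0$. Deformations of Gromov--Witten theory by characteristic classes of the moduli spaces, or to other cohomology theories, are studied in \cite{cog,hk,bhl}. The logarithmic classes used here are Serre dual to motivic Chern classes \cite{bsy}, whose connection with Hecke algebras is developed in \cite{amss}. Denominators of a similar shape occur in the quasimap theory of cotangent bundles of Grassmannians \cite{psz}.

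The earlier proofs of finiteness rest on Gromov--Witten varieties, on the $J$-function, or on semi-infinite flag varieties. We instead reduce to counting rational curves over finite fields, where the generating functions are Eisenstein series. That description of the counts is classical \cite{h2,fmt,peyre}; for motivic versions see \cite{kap,manin,bemsv}. The functional equations alone give the denominator for $G/B$, and a denominator for $G/P$ which is usually too large. To remove its extra factors we read the constant term as a localization formula for the Langlands dual group, an idea taken from Kazhdan and Okounkov \cite{ko}.

\subsection*{Flag varieties}
Let $G\supseteq P\supseteq B\supseteq T$ be a simply connected semisimple group, a parabolic subgroup, a Borel subgroup and a maximal torus, all split over $\Z$. All $K$-groups are those of complex varieties or stacks, and $R(T)=K_T(\mathrm{pt})$. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the set of \emph{coroots}, with simple coroots $\beta_1,\ldots,\beta_r$, Weyl group $W$ and longest element $w_0$. The Levi subgroup $L$ of $P$ has simple coroots $\beta_i$ for $i\in I$, and corresponding data $\Phi_P$, $W_P$, $w_P$.

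A degree on $G/B$ is a sum $d=\sum d_i\beta_i$. We put
\[
 |d|=\sum d_i,\qquad Y_i=yQ_i,\qquad Y^d=\prod Y_i^{d_i},
\]
and let $W$ act by $w(Y^d)=Y^{wd}$, fixing $y$. Degrees on $X=G/P$ are obtained by discarding the $d_i$ with $i\in I$. The anticanonical degree on $X$ is $c_1(d)=|d|+|w_Pd|$. A bar over a function of $Y$ denotes the specialization
\[
 Q_i=1,\quad\text{that is,}\quad Y_i=y\qquad(i\in I).
\]

Let $\check G$ be the complex adjoint group with root system $\Phi$ and maximal torus $\check T$, and let $\fg=\fu_-\oplus\fl\oplus\fu_+$ be the decomposition of its Lie algebra defined by $I$. Choose a principal $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fl$, with $e$ a sum of simple root vectors and $h\in\mathrm{Lie}\,\check T$. Let $A\subseteq\check T\times\C^*$ be the torus defined by $Y_i=y$ for $i\in I$, where $y$ is the coordinate on $\C^*$. In the adjoint action of $A$, the vectors $e$ and $f$ have weights $y$ and $y^{-1}$. Thus $\fu_+$ is a direct sum of $A$-stable irreducible $\mathfrak{sl}_2$-modules, which we call \emph{strings}. (They also govern the stalks in \cite{bfgm} and the poles in \cite{hegde}.)

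Put $\tilde Q^d=y^{c_1(d)/2}Q^d$. Since $h$ acts on $\fg_\beta$ by $|\beta|-|w_P\beta|$, a string of degree $d$ and dimension $2s+1$ has weights $y^{-s}\tilde Q^d,\ldots,y^s\tilde Q^d$. The products
\[
 Z_\pm=\prod_{\beta\in\Phi^+\setminus\Phi_P}\frac{1-\overline{Y^{\pm\beta}}}{1-y\,\overline{Y^{\pm\beta}}}
\]
therefore telescope to $N_\pm/\Delta_\pm$, where
\[
 N_\pm=\prod_{\text{strings}}\bigl(1-y^{-s}\tilde Q^{\pm d}\bigr),\qquad
 \Delta_\pm=\prod_{\text{strings}}\bigl(1-y^{s+1}\tilde Q^{\pm d}\bigr).
\]

\begin{lemma}\label{l.coprime}
For $0<y<1$, and hence for indeterminate $y$, the Laurent polynomial $\Delta_+$ in $Q$ is coprime to $N_+$ and to $\Delta_-$.
\end{lemma}

\begin{proof}
Two of these binomials can share a factor only if the degrees of their strings are proportional. The ratio is then positive, since both degrees are effective and nonzero. But $|\tilde Q^d|>1$ where a factor of $\Delta_+$ vanishes, and $|\tilde Q^d|\le1$ where a factor of $N_+$ or $\Delta_-$ vanishes.
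\end{proof}

So $Z_X=Z_+$ and $\Delta_X=\Delta_+$. We abbreviate $\Delta_{G/B}=\prod_{\beta\in\Phi^+}(1-yY^\beta)$ to $\Delta_B$, and note that $\Delta_X$ divides $\overline{\Delta_B}$.

\subsection*{The logarithmic product}
Write $\lambda_{-y}(\mathcal V)=\sum_p(-y)^p[\bigwedge^p\mathcal V]$. The stack $\Mbar_{0,k}(X,d)$ is smooth and proper, and its boundary $D$ has normal crossings \cite{fp}. For classes in $K_T(X)$ and $k\ge3$, set
\begin{align*}
 \langle a_1,\ldots,a_k\rangle&=\sum_dQ^d\,\chi\Bigl(\Mbar_{0,k}(X,d),\ \lambda_{-y}(\Omega^1(\log D))\prod_j\ev_j^*a_j\Bigr),\\
 (a,b)&=\chi\bigl(X,\ \lambda_{-y}(\Omega^1_X)\,ab\bigr).
\end{align*}
By homogeneity, each evaluation map is a locally trivial fibration of the pair $(\Mbar_{0,k}(X,d),D)$. Hence for $\ba=(a_1,\ldots,a_n)$ with $n\ge2$ we have $\langle\ba,c\rangle=(\sm(\ba),c)$, where
\[
 \sm(\ba)=\sum_dQ^d\,(\ev_{n+1})_*\Bigl(\lambda_{-y}\bigl(\Omega^1_{\ev_{n+1}}(\log D)\bigr)\prod_{j\le n}\ev_j^*a_j\Bigr).
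\]
The operator $\sM(a)=\sm(a,1)$ is the identity modulo $Q$. We define
\[
 \mu(\ba)=\sM^{-1}\sm(\ba)\in K_T(X)[y][[Q]],\qquad a\star b=\mu(a,b).
\]
Equivalently, $\langle a\star b,1,c\rangle=\langle a,b,c\rangle$ for all $c$. At $y=0$ this is the definition of the quantum $K$-product given by Givental and Lee \cite{giv,lee}, and their proof of associativity carries over.

\begin{proposition}\label{p.ring}
The product $\star$ makes $K_T(X)[y][[Q]]$ a commutative associative ring $QK_{T,y}(X)$ with identity $1$.
\end{proposition}

\begin{proof}
Only associativity needs an argument. For $d>0$, the relative logarithmic cotangent bundle of $\Mbar_{0,3}(X,d)\to\Mbar_{0,2}(X,d)$ is the dualizing sheaf twisted by the two markings. Its derived direct image is $\OO$, by the residue at one marking. So $\sM-1$ is $1-y$ times the push-pull operator defined in the same way by the two-pointed spaces of positive degree.

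The fiber of $\Mbar_{0,4}(X,d)\to\Mbar_{0,4}\cong\PP^1$ over the point $12|34$ is a reduced union of smooth boundary divisors. Their $k$-fold intersections are the fiber products over $X$ of two three-pointed spaces, joined by a chain of $k-1$ two-pointed spaces of positive degree. On such an intersection, the residue sequence shows that $\lambda_{-y}(\Omega^1(\log D))$ restricts to $(1-y)^k$ times the corresponding class of the fiber product. By inclusion-exclusion, the Euler characteristic on this fiber with insertions $a,b,c,c'$, summed over all degrees, is
\[
 (1-y)\sum_{k\ge1}\bigl((1-\sM)^{k-1}\sm(a,b),\ \sm(c,c')\bigr)=(1-y)\,\langle a\star b,c,c'\rangle .
\]
All points of $\PP^1$ have the same $K$-class, so this is symmetric in $a,b,c$. Hence so is $(a\star b)\star c$.
\end{proof}

\subsection*{Counting points}
Let $S$ be a power of $X$. A \emph{model over $S$} consists of a smooth separated $T$-scheme $U$ of finite type over $\Z$, of pure relative dimension $\dim U$, an equivariant map $g\colon U\to S$, and an equivariant compactification of $U_\C$ to which $g$ extends. The compactification must be a smooth Deligne--Mumford stack with projective coarse space and normal crossings boundary $D$. We put
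\[
 \Lambda(U)=g_*\lambda_{-y}(\Omega^1(\log D))\in K_T(S)[y],\qquad
 \nu_U(s)=q^{-\dim U}\,\#g^{-1}(s)(\Fq)
\]
for $s\in S(\Fq)$.

\begin{lemma}\label{l.transfer}
Let $U_k$ be finitely many models over $S$, and let $\alpha_k\in\Q[y]$. If $\sum_k\alpha_k(1/q)\,\nu_{U_k}=0$ for every prime power $q$, then $\sum_k\alpha_k(y)\Lambda(U_k)=0$.
\end{lemma}

\begin{proof}
Let $\mathsf E(Z;u,v)$ be the Hodge--Deligne polynomial with compact supports. We use two facts about it. First, a class in the Grothendieck ring of complex varieties has $\mathsf E=0$ if it has a spreading out whose point counts over all finite fields vanish \cite[Theorem~6.1.2]{katz}. Second, for a compactification $\tilde Z\supseteq Z$ of the above kind, $H^i(\tilde Z,\Omega^p(\log D))=\mathrm{gr}_F^pH^{p+i}(Z)$ \cite[\S1]{st}. By Poincar\'e duality,
\begin{equation}\label{e.hodge}
 \chi\bigl(\tilde Z,\lambda_{-y}(\Omega^1(\log D))\bigr)=y^{\dim Z}\,\mathsf E(Z;1/y,1).
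\end{equation}

Say $S=X^l$, and let $S'=(\mathbb A^m\setminus0)^r\times^T(G/B)^l$. A class in $K_T(S)$ vanishes if its pullback to $S'$ vanishes for every $m$, because $K_T(S)$ embeds in the free $R(T)$-module $K_T((G/B)^l)$. Each $U_k$ induces a scheme $U_k'\to S'$ with the same fibers, together with a compactification. The non-equivariant class $\Lambda(U'_k)$ is the pullback of $\Lambda(U_k)$ times $\lambda_{-y}$ of a bundle independent of $k$, and that factor is invertible over $\Q(y)$. So it suffices to show that $\xi=\sum\alpha_k\Lambda(U_k')$ vanishes in $K(S')\otimes\Q(y)$.

Take very ample bundles $\cL_1,\ldots,\cL_j$ on $S'$, with $j\ge0$, and a general divisor in each linear system. Let $Z_k\subseteq U_k'$ be the preimage of the intersection of these divisors. By Bertini's theorem, the preimage in the compactification is smooth of codimension $j$ and transverse to the boundary. Put $\eta(\cL)=(1-\cL^{-1})/(1-y\cL^{-1})$. The conormal sequence and \eqref{e.hodge} give
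\[
 \chi\bigl(S',\ \xi\,\eta(\cL_1)\cdots\eta(\cL_j)\bigr)=\sum_k\alpha_k(y)\,y^{\dim U_k'-j}\,\mathsf E(Z_k;1/y,1).
\]
After spreading out the divisors, the hypothesis gives
\[
 \sum_k\alpha_k(1/q)\,q^{-\dim U_k'}\,\#Z_k(\Fq)=0.
\]
Clear denominators and replace $q$ by $[\mathbb A^1]$. The first fact then shows that the Euler characteristic above is zero.

The class $\eta=\eta(\cL)$ is nilpotent and $\cL^{-1}=(1-\eta)/(1-y\eta)$. Since $K(S')$ is generated by line bundles, the monomials in these classes span $K(S')\otimes\Q(y)$. The Euler pairing on the cellular variety $S'$ is nondegenerate, so $\xi=0$.
\end{proof}

\emph{From here until Theorem~\ref{t.main}, we work over a fixed field $\Fq$ and set $y=1/q$.} Let $V$ be the space of complex functions on $(G/B)(\Fq)$, with the pairing $(a,b)=\sum_xa(x)b(x)$. Let $V_P\subseteq V$ consist of the functions pulled back from $X(\Fq)$. Fix $n\ge1$ and distinct points $p_1,\ldots,p_{n+1}\in\PP^1(\Fq)$. For $\ba\in V_P^n$ and $x\in X(\Fq)$, put
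\[
 \sm_X(\ba)(x)=\sum_{\substack{\tau\colon\PP^1\to X\\ \tau(p_{n+1})=x}}y^{c_1(\deg\tau)}Q^{\deg\tau}\prod_{j\le n}a_j(\tau(p_j)).
\]
For $n=1$ this is an operator $\sM_X$, which is independent of the two points and is the identity modulo $Q$. The counting analogue of $\mu$ is $\mu_X=\sM_X^{-1}\sm_X$.

\subsection*{Eisenstein series}
Let $P_i$ be the $i$th minimal parabolic, and let $\pi_i\in\mathrm{End}\,V$ be the average along the fibers of $G/B\to G/P_i$. A function is \emph{$i$-even} if $\pi_i$ fixes it, and \emph{$i$-odd} if $\pi_i$ kills it. The operators $T_i=(q+1)\pi_i-1$ generate the Hecke algebra $H\subseteq\mathrm{End}\,V$, which has the basis $\{T_w\}_{w\in W}$. Put
\[
 \varrho(z)=\frac{z-y}{1-yz},\qquad
 R_i(z)=\pi_i+\varrho(z)(1-\pi_i)=\frac{y(1-z)T_i+(1-y)z}{1-yz}.
\]
These are the usual normalized intertwiners. By their braid relations \cite[\S5]{lus}, there are unique elements $R_w\in H\otimes\C(Y)$ with $R_{\mathrm{id}}=1$ and
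\begin{equation}\label{e.cocycle}
 R_{ws_i}=R_i(Y^{w\beta_i})R_w,\qquad R_{vw}=v(R_w)R_v .
\end{equation}
Here and below, $W$ acts on operators and multilinear forms through their coefficients. A reduced word writes $R_w$ as a product of factors $R_j(Y^\beta)$, one for each $\beta\in\Phi^+\cap w\Phi^-$. We set $R=R_{w_0}$, and write $R(0)$ for its value at $Y=0$, which is invertible.

Let $\cP$ be a generically trivial $G$-bundle on $\PP^1$, trivialized at the points $p_j$. For $a_1,\ldots,a_{n+1}\in V$, define
\[
 E_\cP(a_1,\ldots,a_{n+1})=\sum_\sigma y^{|\deg\sigma|}\,Y^{\deg\sigma}\prod_ja_j(\sigma(p_j)),
\]
where $\sigma$ runs over the sections of $\cP/B$. The degrees are bounded below, and each occurs finitely often. We normalize by
\[
 F_\cP=\kappa\,E_\cP,\qquad \kappa=\prod_{\beta\in\Phi^+}\frac{1-Y^\beta/y}{1-Y^\beta},
\]
and write $F$ when $\cP$ is trivial with its standard trivializations.

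Let $\cA_i$ be the ring of Laurent series in the $Y_j$, $j\ne i$, with coefficients in $\C[Y_i^{\pm1}]$. The reflection $s_i$ acts on $\cA_i$ and on $\cA_i\otimes_{\C[Y_i]}\C(Y_i)$. The next lemma is the rank one calculation behind the functional equation (cf.\ \cite{h2,kap}), with the poles made explicit.

\begin{lemma}\label{l.rankone}
Suppose that $k$ of the $a_j$ are $i$-odd and the others are $i$-even, and let $\psi=F_\cP(a_1,\ldots,a_{n+1})$. Then $\psi\in\cA_i$ if $k=0$, and
\[
 \psi\in(Y_i-y)(1-yY_i)^{1-k}\cA_i\qquad\text{if }k>0.
\]
In both cases $\psi=\varrho(Y_i)^k\,s_i(\psi)$.
\end{lemma}

\begin{proof}
Put $z=Y_i$ and $t=yz$. Fix a section of $\cP/P_i$. Its lifts to $\cP/B$ are the line subbundles $\cL$ of a rank two bundle $\cE$. Their degrees differ only in the coordinate $d_i=-\deg\cL$, and $s_i$ replaces $d_i$ by $m_0-d_i$, where $m_0=-\deg\cE$. The even functions take the same value on all lifts.

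For $\cF\cong\OO(-m)\oplus\OO(-m')$ with $m\le m'$, counting coprime pairs of binary forms gives
\[
 \sum_{\cL\subset\cF}t^{-\deg\cL}=t^m+q^{m'-m+1}\,t^{m'}\,\frac{1-t}{1-q^2t}.
\]
The product of this series with $(1-z/y)/(1-z)$ is the Laurent polynomial
\[
 b_\cF(z)=y^{m-1}\,\frac{(y-z)z^m+(1-yz)z^{m'}}{1-z}.
\]
It satisfies $b_\cF(z)=z^{m+m'}b_\cF(1/z)$, and $b_\cF(y)=(1+y)y^{m+m'-1}$ depends only on $\deg\cF$.

Let $J$ index the odd functions. For a tuple $x=(x_j)_{j\in J}$ of rational lines in the fibers $\cE_{p_j}$, let $\cF_x\subseteq\cE$ be the sheaf of sections whose value at $p_j$ lies in $x_j$. It has degree $-m_0-k$. The map $\cL\mapsto\cL\cap\cF_x$ is a bijection on line subbundles, and it lowers the degree by the number of $j\in J$ with $\cL_{p_j}\ne x_j$. An odd function sums to zero on each fiber, so
\[
 \sum_xb_{\cF_x}(z)\prod_{j\in J}a_j(x_j)
 =(1-t)^k\,\frac{1-z/y}{1-z}\sum_{\cL\subset\cE}t^{-\deg\cL}\prod_{j\in J}a_j(\cL_{p_j}).
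\]
The left side is a Laurent polynomial $b$ with $b(z)=z^{m_0+k}b(1/z)$. If $k>0$ it vanishes at $z=y$, and hence also at $z=1/y$. Now sum over the sections of $\cP/P_i$. The lemma follows, since the factors of $\kappa$ with $\beta\ne\beta_i$ multiply to an $s_i$-invariant element of $\cA_i$.
\end{proof}

\begin{lemma}\label{l.support}
Let $C$ be the real cone spanned by the $\beta_i$, and let $k\ge0$ be an integer. Let $\Psi$ be a series in $Y$ with exponents in $d_0+C$ and coefficients in a finite-dimensional vector space. Suppose that for each $i$ there is a basis in which every coordinate $\psi$ of $\Psi$ lies in $\cA_i$ and satisfies
\[
 s_i(\psi)=Y_i^{-k}\varrho(Y_i)^l\,\psi\qquad\text{for some }l\in\Z.
\]
Then $\Psi$ is a Laurent polynomial. If $d_0=0$, its exponents lie in $k\Pi_{G/B}$.
\end{lemma}

\begin{proof}
Let $\rho$ be the half-sum of $\Phi^+$, and put $w\cdot d=w(d-k\rho)+k\rho$. A line parallel to $\beta_i$ contains finitely many exponents of $\psi$. Since $\varrho(0)$ is finite and nonzero, comparing lowest terms shows that the first and last of them are exchanged by $d\mapsto s_id+k\beta_i=s_i\cdot d$. So the convex hull of the exponents of $\Psi$ is stable under this action of $W$, and it lies in $\bigcap_ww\cdot(d_0+C)$. That set is bounded, because $w_0C=-C$. For $d_0=0$ it is $k\rho+\mathrm{conv}(Wk\rho)=k\sum_{\beta\in\Phi^+}[0,\beta]=k\Pi_{G/B}$.
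\end{proof}

\begin{proposition}\label{p.borel}
\textup{(a)} For every $\cP$, the form $\Delta_B^{n+1}F_\cP$ is a Laurent polynomial in $Y$, and for $w\in W$ we have
\begin{equation}\label{e.fe}
 F_\cP(a_1,\ldots,a_{n+1})=(wF_\cP)(R_wa_1,\ldots,R_wa_{n+1}).
\end{equation}

\textup{(b)} Put $\Gamma=R(0)^{-1}R$. Then $F(\ba,c)=(\mu_{G/B}(\ba),\Gamma c)$, and $\Delta_B^{n-1}\mu_{G/B}(\ba)$ is a polynomial with exponents in $(n-1)\Pi_{G/B}$.
\end{proposition}

\begin{proof}
We have $s_i(\Delta_B)=Y_i^{-1}\varrho(Y_i)\Delta_B$. So by Lemma~\ref{l.rankone}, we may apply Lemma~\ref{l.support} to $\Delta_B^{n+1}F_\cP$ with $k=n+1$. Lemma~\ref{l.rankone} also gives \eqref{e.fe} for simple reflections, and \eqref{e.cocycle} extends it to all $w$. This proves (a).

For (b), consider the power series $\Psi(\ba,c)=F(\ba,R^{-1}c)$. Fix $i$, define $i^*$ by $\beta_{i^*}=-w_0\beta_i$, and put $\Theta=s_i(R_{s_iw_0})$. By \eqref{e.cocycle},
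\begin{equation}\label{e.theta}
 R=\Theta\,R_i(Y_i)=R_{i^*}(Y_i)\,s_i(\Theta).
\end{equation}
The factors of $\Theta$ are indexed by $\Phi^+\setminus\{\beta_i\}$, so $\Theta^{-1}$ has entries in $\cA_i$.

Split $\Theta^{-1}c$ into its even and odd parts. By Lemma~\ref{l.rankone}, the even part contributes to $\Psi$ a pole of order at most $n-1$ along $1-yY_i$. The odd part is multiplied by $(1-yY_i)/(Y_i-y)$, so the same lemma gives the same bound for it, with no other pole. Hence $\Delta_B^{n-1}\Psi$ has entries in $\cA_i$. Next, \eqref{e.fe} and \eqref{e.theta} give
\[
 \Psi(\ba,c)=(s_i\Psi)\bigl(R_i(Y_i)a_1,\ldots,R_i(Y_i)a_n,\ R_{i^*}(Y_i)^{-1}c\bigr).
\]
Use eigenvectors of $\pi_i$ in the first $n$ arguments, and of $\pi_{i^*}$ in the last. Lemma~\ref{l.support} then shows that $\Delta_B^{n-1}\Psi$ is a polynomial with exponents in $(n-1)\Pi_{G/B}$.

For $n=1$ this says that $\Psi$ is constant, so $F(a,c)=(a,\Gamma c)$. For general $n$, the definitions give $F(\ba,c)=F(\mu_{G/B}(\ba),c)$. Thus $\Psi(\ba,c)=(\mu_{G/B}(\ba),R(0)^{-1}c)$, which proves (b).
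\end{proof}

\subsection*{Constant terms}
Let $\mathbb K=\Fq(\PP^1)$, with ad\`eles $\mathbf A$ and integral ad\`eles $\mathbf O$. The bundles $\cP$ are the points of $G(\mathbb K)\backslash G(\mathbf A)$ modulo the principal congruence subgroup of $G(\mathbf O)$ at the $p_j$. For small $Y$, the function $\cP\mapsto E_\cP$ is a convergent Eisenstein series induced from $B$. We write $\varphi^{P'}$ for the constant term of a function $\varphi$ along a standard parabolic $P'$. Each of its values is a finite weighted average of values of $\varphi$.

Let $t\in T(\mathbf A)$ have degree $d$, and let $g\in G(\mathbf O)$. The bundle $tg$ has a tautological $B$-reduction of degree $d$, whose values $x_j\in(G/B)(\Fq)$ at the marked points depend only on $g$. Langlands' formula \cite[II.1.7]{mw} has the form
\[
 E^B(tg)=y^{|d|}\sum_{w\in W}Y^{wd}\,E_w(g),\qquad E_{\mathrm{id}}(g)=\prod_ja_j(x_j),
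\]
with $E_w$ independent of $t$. The characters $d\mapsto Y^{wd}$ are linearly independent over $\C(Y)$. So the $E_w$ are rational in $Y$, and we may compare coefficients of $Y^{wd}$ in \eqref{e.fe}. This gives
\begin{equation}\label{e.ct}
 \kappa\,E^B(tg)=y^{|d|}\sum_{w\in W}w(\kappa\,Y^d)\prod_j(R_wa_j)(x_j).
\end{equation}
Without marked points this is the Gindikin--Karpelevich formula, which also holds for the split reductive group $L$ \cite{h2}.

Since $\overline{\Delta_B}\ne0$, the specializations $\overline{F_\cP}$, $\overline{R_w}$, $\overline\Gamma$ and $\overline{\mu_{G/B}}$ are defined. The passage to $G/P$ by setting $Q_i=1$ is modeled on \cite{kato2}.

\begin{lemma}\label{l.parabolic}
The operator $\overline\Gamma$ is self-adjoint, has image in $V_P\otimes\C(Q)$, and is invertible on that space. For $\ba\in V_P^n$ and $c\in V_P$,
\begin{equation}\label{e.parabolic}
 \overline F(\ba,c)=(\mu_X(\ba),\overline\Gamma c).
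\end{equation}
Consequently $\mu_X(\ba)$ is the orthogonal projection of $\overline{\mu_{G/B}}(\ba)$ to $V_P$.
\end{lemma}

\begin{proof}
The lifts to $G/B$ of a map $\tau\colon\PP^1\to X$ are the Borel reductions of a generically trivial $L$-bundle. Such a bundle is induced from a $T$-bundle \cite{h1}, say of degree $d$. Acting by $W_P$, we may assume that the line bundles attached to the roots of $B\cap L$ have nonnegative degree. They then have no $H^1$, so the Eisenstein series of $L$ at this bundle equals its constant term. If $\kappa_P$ is the part of $\kappa$ indexed by $\Phi_P^+$, we get
\[
 \kappa_P\sum_{\sigma\text{ lifting }\tau}y^{|\deg\sigma|}Y^{\deg\sigma}=y^{|d|}\sum_{w\in W_P}w(\kappa_PY^d).
\]
The right side is a Laurent polynomial. On setting $Y_i=y$ for $i\in I$, only the term $w=w_P$ survives. It equals $\overline{w_P(\kappa_P)}\,y^{c_1(\deg\tau)}Q^{\deg\tau}$, and the first factor is a nonzero constant. Summing over $\tau$ gives
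\[
 \overline F(\ba,c)=\gamma\cdot(\sm_X(\ba),c),
\]
where $\gamma$ is an invertible power series depending only on $P$ and $q$. The case $n=1$ reads $(a,\overline\Gamma c)=\gamma\cdot(\sM_Xa,c)$. This proves \eqref{e.parabolic}, and shows that the form $(a,\overline\Gamma c)$ is nondegenerate on $V_P$.

An automorphism of $\PP^1$ exchanges any two rational points, so $\Gamma$ is self-adjoint. For $i\in I$ we have $\overline\Gamma=\overline\Gamma\pi_i$, by \eqref{e.theta} and $R_i(y)=\pi_i$. Hence $\overline\Gamma=\pi_i\overline\Gamma$, and the image lies in $V_P\otimes\C(Q)$. The last assertion follows by comparing \eqref{e.parabolic} with Proposition~\ref{p.borel}(b).
\end{proof}

Thus $\overline{\Delta_B}^{\,n-1}$ is a denominator for $\mu_X$. To find which of its factors are needed, we use Langlands' principle that the poles of an Eisenstein series are those of its constant term, in the following form.

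\begin{lemma}\label{l.principle}
Let $\varphi$ be a complex function on the set of bundles $\cP$. Suppose that it satisfies every finite $\C$-linear relation satisfied by the series $E_\cP$ identically in $Y$ and in the $a_j$. If $\varphi^B=0$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Suppose $\varphi\ne0$. Let $P'$, possibly $G$, be minimal among the standard parabolics with $\varphi^{P'}\ne0$. Its Levi subgroup $L'$ is not $T$. For some $g\in G(\mathbf O)$, the function $m\mapsto\varphi^{P'}(mg)$ on $L'(\mathbb K)\backslash L'(\mathbf A)$ is nonzero, and it is cuspidal by minimality. Restrict it to the $L'$-bundles of one degree for which it is nonzero, and let $\psi$ be the complex conjugate of the result. Then $\psi$ is still cuspidal. By Harder's theorem, a cuspidal function of fixed level and degree has compact support \cite[Theorem~1.2.1]{h2}.

The constant term $E^{P'}(mg)$ is a finite sum of Eisenstein series induced from $B\cap L'$ \cite[II.1.7]{mw}. Unfolding them gives $\int\psi(m)E^{P'}(mg)\,dm=0$. This is a finite linear relation among the $E_\cP$, so it holds for $\varphi$. That means $\int|\psi|^2=0$, a contradiction.
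\end{proof}

\subsection*{The Slodowy variety}
Every term of \eqref{e.ct} can be specialized, and $\overline{w(\kappa)}$ vanishes unless $w$ lies in
\[
 \cW=\{w\in W: w^{-1}\beta_i\in\Phi^-\text{ for all }i\in I\}.
\]
For $\phi\colon\cW\to\C(Q)$, put $\int\phi=\sum_{w\in\cW}\overline{w(\kappa)}\,\phi(w)$. On functions on $W$, define
\[
 (C_i\phi)(w)=\frac{(y-z)\phi(w)+(1-yz)\phi(ws_i)}{1-z},\qquad z=Y^{w\beta_i}.
\]
If $w\in\cW$ and $ws_i\notin\cW$, then $w\beta_i=-\beta_j$ for some $j\in I$, so $1-y\overline z=0$. Thus $C_i$ specializes to an operator on functions $\cW\to\C(Q)$. It is self-adjoint for the pairing $\int\phi\psi$, because $w(\kappa)(1-yz)/(1-z)$ is unchanged by $w\mapsto ws_i$.

Put $w_+=w_0$ and $w_-=w_P$, and let $\delta_\pm$ be the indicator function of $w_\pm\in\cW$. From the definitions,
\begin{equation}\label{e.unit}
 \overline{w_\pm(\kappa)}\,Z_\pm\in\C^*.
\end{equation}
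Let $\cI_\pm$ be the $\C$-span of all the functions $C_{i_1}\cdots C_{i_k}(Z_\pm\delta_\pm)$, with $k\ge0$.

\begin{lemma}\label{l.coefficients}
Let $x\in(G/B)(\Fq)$. For $a\in V$, the function $w\mapsto(\overline{R_w}a)(x)$ lies in $\cI_+$. If $c\in V\otimes\C(Q)$ and $\overline Rc\in V$, then $w\mapsto(\overline{R_w}c)(x)$ lies in $\cI_-$.
\end{lemma}

\begin{proof}
Let $v$ be the identity or $w_Pw_0$, and put $R^v_w=R_wR_v^{-1}=v(R_{v^{-1}w})$. Its denominators are among the $1-yY^\beta$ with $\beta\in v\Phi^+$. This set of coroots does not meet $\Phi_P^-$, so $\overline{R^v_w}$ is defined.

For a linear functional $\ell$ on $H$, let $\phi_\ell(w)=\ell(R^v_w)$. The first formula in \eqref{e.cocycle} gives $C_i\phi_\ell=\phi_{\ell'}$, where $\ell'(\,\cdot\,)=(1+y)\ell(\pi_i\,\cdot\,)$. Let $\ell_0$ be the coefficient of $T_{w_0}$. The matrix $\ell_0(T_uT_{u'})$ is invertible, by triangularity with respect to length, so $\ell_0$ generates $H^*$ under the operations $\ell\mapsto\ell'$. The function $\phi_{\ell_0}$ is supported at $vw_0$, where its value is
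\begin{equation}\label{e.top}
 \prod_{\beta\in v\Phi^+}\frac{y(1-Y^\beta)}{1-yY^\beta}.
\end{equation}
It therefore specializes to a nonzero constant times $Z_+\delta_+$ for the first choice of $v$, and times $Z_-\delta_-$ for the second. So all matrix coefficients of $w\mapsto\overline{R^v_w}$ lie in $\cI_+$ or $\cI_-$, respectively. This proves the first assertion.

Now take $v=w_Pw_0$ and $c'=\overline Rc\in V$. It suffices to show that $\overline{R_w}c=\overline{R^v_w}c'$ for $w\in\cW$. By \eqref{e.theta}, $c'$ is $i^*$-even for all $i\in I$. The element $v^{-1}w_0=w_0w_Pw_0$ is a product of the reflections $s_{i^*}$ with $i\in I$, so $\overline{R^v_{w_0}}c'=c'$. Put $R'=w(R_{w^{-1}w_0})$, so that $R'R_w=R$ and $R'R^v_w=R^v_{w_0}$. The factors of $R'$ are indexed by $\Phi^+\cap w\Phi^+$, which does not meet $\Phi_P$ when $w\in\cW$. So $\overline{R'}$ is defined and invertible. It sends both $\overline{R_w}c$ and $\overline{R^v_w}c'$ to $c'$, so they are equal.
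\end{proof}

The geometric form of the operators $C_i$ in the next proof is that of \cite{kl,cg}.

\begin{lemma}\label{l.slodowy}
There is a $\C[Q^{\pm1}]$-algebra $\cK$ of functions $\cW\to\C[Q^{\pm1}]$ which is stable under all $C_i$ and contains $N_+\delta_+$, $N_-\delta_-$ and all the functions $w\mapsto\overline{Y^{wd}}$.
\end{lemma}

\begin{proof}
Consider the variety
\[
 \cS=\{(\fb,\xi):\ \fb\subset\fg\text{ a Borel subalgebra},\ \xi\in[\fb,\fb]\cap(e+\fg^f)\}.
\]
The map $\check G\times(e+\fg^f)\to\fg$ is smooth \cite[\S7.4]{slo}. So $\cS$ is smooth, as is the preimage of $e+\fg^f$ in any smooth $\check G$-variety mapping equivariantly to $\fg$. Let $A$ act on $\cS$ by conjugation, followed by scaling $\xi$ by $y^{-1}$. Let $\fb_w$ be the Borel subalgebra with roots $w\Phi^-$. It contains $e$ exactly when $w\in\cW$, and then $(\fb_w,e)$ is an $A$-fixed point of $\cS$. Restrict classes in $K_A(\cS)$ to these points and set $y=1/q$. Let $\cK$ be the $\C$-span of the resulting functions. It is an algebra, and the homogeneous line bundles give the functions $\overline{Y^{wd}}$.

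Let $\iota\colon\mathcal D\hookrightarrow\cS$ be the smooth divisor where $\xi$ lies in the nilradical of the minimal parabolic of type $i$ containing $\fb$. Replacing $\fb$ by that parabolic defines a $\PP^1$-bundle $\varpi$ from $\mathcal D$ to a smooth variety. The point $(\fb_w,e)$ lies in $\mathcal D$ exactly when $ws_i\in\cW$. With $z=\overline{Y^{w\beta_i}}$, the conormal weight of $\mathcal D$ there is $yz$, and the tangent weight of the fiber of $\varpi$ is $z$. By localization on the fiber,
\[
 (\iota_*\varpi^*\varpi_*\iota^*\phi)(w)=(1-yz)\,\frac{\phi(ws_i)-z\phi(w)}{1-z}=(C_i\phi)(w)-y(1+z)\phi(w).
\]
If $ws_i\notin\cW$, the two outer expressions both vanish. Hence $C_i\cK\subseteq\cK$.

Finally, $\cS_\pm=\{\fb_{w_\pm}\}\times(e+\fu_\pm^f)$ is a smooth closed $A$-stable subvariety of $\cS$, containing just one of the fixed points above. Write $\fb=\fb_{w_\pm}$, which is the sum of $\fu_\pm$ and a Borel subalgebra of $\fl$. In terms of the adjoint action, the tangent space of $\cS$ at that point has character
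\[
 \fg/\fb+y^{-1}[\fb,\fb]-y^{-1}\fg/\fg^f.
\]
The terms coming from $\fl$ form the part of degree zero in $Q$. That part has dimension zero, since $e$ is principal in $\fl$. The terms coming from $\fu_\pm$ add up to $y^{-1}\fu_\pm^f$, the tangent space of $\cS_\pm$. Since $\mathrm{ad}\,e$ identifies $\fu_\mp/\fu_\mp^e$ with $y^{-1}\fu_\mp/\fu_\mp^f$, the remaining terms add up to $\fu_\mp^e$. So the conormal weights of $\cS_\pm$ are the lowest weights $y^{-s}\tilde Q^{\pm d}$ of the $\mathfrak{sl}_2$-summands of $\fu_\pm$. The class of $\OO_{\cS_\pm}$ therefore restricts to $N_\pm\delta_\pm$.
\end{proof}

\subsection*{Finiteness}
We first prove the counting version of the theorem.

\begin{proposition}\label{p.count}
For $\ba\in V_P^n$, the series $\Delta_X^{n-1}\mu_X(\ba)$ is a polynomial in $Q$ with exponents in $(n-1)\Pi_X$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.slodowy}, $\Delta_\pm\cI_\pm\subseteq\cK$. By self-adjointness of the $C_i$ and \eqref{e.unit}, we also have $\int\phi\psi\in\C[Q^{\pm1}]$ whenever $\phi\in\cK$ and $\psi\in\cI_\pm$.

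Fix $c'\in V_P$, and use Lemma~\ref{l.parabolic} to choose $c\in V_P\otimes\C(Q)$ with $\overline\Gamma c=c'$. Then $\overline Rc=R(0)c'\in V$. By \eqref{e.ct} and Lemma~\ref{l.coefficients}, each value of the constant term of $\cP\mapsto\overline{F_\cP}(\ba,c)$ along $B$ has the form
\[
 \Xi=\int\phi_0\,\phi_1\cdots\phi_n\,\psi,\qquad \phi_0\in\cK,\quad\phi_1,\ldots,\phi_n\in\cI_+,\quad\psi\in\cI_-.
\]
Pairing $\psi$ with the product of the other factors shows that $\Delta_+^n\Xi$ is a Laurent polynomial. Doing the same with $\phi_n$ shows that $\Delta_+^{n-1}\Delta_-\Xi$ is one too. By Lemma~\ref{l.coprime}, so is $\Delta_X^{n-1}\Xi$.

Let $\theta$ be any $\C$-linear functional on $\C(Q)$ which kills $\C[Q^{\pm1}]$. The function
\[
 \varphi(\cP)=\theta\bigl(\Delta_X^{n-1}\,\overline{F_\cP}(\ba,c)\bigr)
\]
satisfies the hypotheses of Lemma~\ref{l.principle}, so it vanishes. Take $\cP$ trivial and use \eqref{e.parabolic}. Since $\theta$ and $c'$ are arbitrary, $\Delta_X^{n-1}\mu_X(\ba)$ is a Laurent polynomial.

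Let $\Pi'$ be the Newton polytope of a nonzero coordinate of it, and let $\Pi''$ be that of the polynomial $\overline{\Delta_B}/\Delta_X$. The projection of $\Pi_{G/B}$ is the Newton polytope of $\overline{\Delta_B}$, which is $\Pi_X+\Pi''$. So Proposition~\ref{p.borel}(b) and Lemma~\ref{l.parabolic} give
\[
 \Pi'+(n-1)\Pi''\subseteq(n-1)\Pi_X+(n-1)\Pi''.
\]
Comparing support functions, we conclude that $\Pi'\subseteq(n-1)\Pi_X$.
\end{proof}

We now return to $K$-theory, so that $y$ is again an indeterminate.

\begin{theorem}\label{t.main}
Let $X=G/P$.

\textup{(a)} For $n\ge2$ and $a_1,\ldots,a_n\in K_T(X)$, the series $\Delta_X^{n-1}\mu(a_1,\ldots,a_n)$ lies in $K_T(X)[y,Q]$, and its exponents in $Q$ lie in $(n-1)\Pi_X$. In particular, in any $R(T)$-basis of $K_T(X)$, the structure constants of $QK_{T,y}(X)$ lie in $\Delta_X^{-1}R(T)[y,Q]$.

\textup{(b)} If a polynomial in $Q$ over the fraction field of $R(T)[y]$ clears the denominators of all the structure constants, then it is divisible by $\Delta_X$.
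\end{theorem}

\begin{proof}
For a sequence of effective degrees $\bd=(d^0,\ldots,d^k)$ with $d^1,\ldots,d^k$ nonzero, form
\[
 \Mbar_{0,n+1}(X,d^0)\times_X\Mbar_{0,3}(X,d^1)\times_X\cdots\times_X\Mbar_{0,3}(X,d^k),
\]
matching the last marking of each factor with the first marking of the next. Let $U_\bd$ be the open part where all the curves are irreducible. It is a model over $X^{n+1}$, by the first $n$ markings of the first factor and the last marking of the last factor. Put $\epsilon_\bd=(-1)^kQ^{d^0+\cdots+d^k}$. Expanding $\sM^{-1}$ as a geometric series and using flat base change, we find
\[
 (\mu(\ba),c)=\sum_\bd\epsilon_\bd\,\chi\bigl(X^{n+1},\ \Lambda(U_\bd)\cdot a_1\boxtimes\cdots\boxtimes a_n\boxtimes c\bigr).
\]
In the same way, $\sum_\bd\epsilon_\bd\,\nu_{U_\bd}$ is $q^{2-n-\dim X}$ times the kernel of $\mu_X$, summed over the configurations of marked points in $\mathcal M_{0,n+1}(\Fq)$.

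Let $d\notin(n-1)\Pi_X$. By Proposition~\ref{p.count}, the coefficient of $Q^d$ in $\Delta_X^{n-1}\sum\epsilon_\bd\nu_{U_\bd}$ vanishes at $y=1/q$, for every $q$. This is a finite relation to which Lemma~\ref{l.transfer} applies. So the coefficient of $Q^d$ in $\Delta_X^{n-1}(\mu(\ba),c)$ vanishes for every $c$. The pairing is nondegenerate, since it is so at $y=0$. This proves (a).

For (b), take $n=2$. Over $\Fq$ we have $\overline\Gamma1=1$, so \eqref{e.parabolic} gives
\[
 (\mu_X(a,b),1)=\overline F(a,b,1)=(a,\overline\Gamma b).
\]
Write $\overline\Gamma=\sum_w\gamma_wT_w$. The formula $\Gamma=R(0)^{-1}R$ makes sense in the generic Hecke algebra, so the $\gamma_w$ are the values at $y=1/q$ of fixed elements of $\overline{\Delta_B}^{\,-1}\Z[y^{\pm1},Q]$. By Lemma~\ref{l.parabolic}, $\gamma_w$ depends only on $W_PwW_P$, that is, on the corresponding $G$-orbit $O\subseteq X\times X$. Each orbit becomes a model over $X\times X$ by equivariant resolution of its closure. Regarding the $U_\bd$ as models over $X\times X$ by the first two markings, we obtain
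\[
 \sum_\bd\epsilon_\bd\,\nu_{U_\bd}=\sum_O\gamma_O\,\nu_O,
\]
where $\gamma_O$ is $\gamma_w$ times a nonzero element of $\Z[y^{\pm1}]$. Apply Lemma~\ref{l.transfer} to each coefficient in $Q$, after clearing denominators in $y$. In $K$-theory this gives
\[
 (a\star b,1)=\sum_O\gamma_O\,\chi\bigl(X\times X,\ \Lambda(O)\cdot a\boxtimes b\bigr).
\]

Schubert varieties have rational singularities. So at $y=0$ the $\Lambda(O)$ are the structure sheaves of the orbit closures, and their restrictions to $\{P/P\}\times X$ are distinct Schubert classes. Hence the $\Lambda(O)$ are linearly independent. It follows that every $\gamma_w$ is a linear combination of structure constants over the fraction field of $R(T)[y]$. The same is then true of the coefficient of $T_{w_0}$ in $\overline R=R(0)\overline\Gamma$. By \eqref{e.top}, that coefficient is $N_+/\Delta_X$ times a nonzero element of $\Q(y)$. Lemma~\ref{l.coprime} completes the proof.
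\end{proof}

\begin{remark*}
For the product, the polytope in (a) cannot be made smaller, since $1\star1=1$. We do not claim that the exponent $n-1$ is optimal for $n>2$, or that all of $\Pi_X$ is needed at $y=0$. For $Gr(k,m)$ with $2k\le m$ we have $\Pi_X=[0,k]$, which is the sharp bound of \cite{bcmp1}.

For $X=\PP^1$, let $x$ be the non-equivariant class of a point. The coefficient of $Q$ in both $\langle x,x,x\rangle$ and $\langle x,x,1\rangle$ is $(1-y)^3$. Since $\Pi_X=[0,1]$, the theorem determines the product in all degrees:
\[
 x\star x=\frac{(1-y)(1-y-2yx)\,Q}{1-y^2Q}.
\]
At $y=0$ this is the familiar relation $x\star x=Q$.
\end{remark*}

\end{document}
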